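\documentclass[a4paper,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newcommand\ov{\overline}
\newcommand\bfN{{\mathbf{N}}}
\newcommand\BQ{{\mathbb{Q}}}
\newcommand\BZ{{\mathbb{Z}}}
\newcommand\BF{{\mathbb{F}}}
\newcommand\BE{{\mathbb{E}}}
\newcommand\CD{{\mathcal{D}}}
\newcommand\CG{{\mathcal{G}}}
\newcommand\CL{{\mathcal{L}}}
\newcommand\CO{{\mathcal{O}}}
\newcommand\CR{{\mathcal{R}}}
\newcommand\CT{{\mathcal{T}}}
\newcommand\CW{{\mathcal{W}}}
\newcommand\fl{{\mathfrak{l}}}
\newcommand\fm{{\mathfrak{m}}}
\newcommand\fp{{\mathfrak{p}}}
\newcommand\fq{{\mathfrak{q}}}
\newcommand\Gal{{\mathrm{Gal}}}
\newcommand\tr{{\mathrm{tr}}}
\newcommand\pair{{\langle\ ,\ \rangle}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\title[The Barrucand--Cohn types of $\mathbb{Q}(n^{1/3})$]{The distribution of the Barrucand--Cohn types of pure cubic fields}
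\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barrucand and Cohn divided the fields $F=\BQ(\sqrt[3]{n})$ into three types according to the units of $K=F(\sqrt{-3})$. We prove an asymptotic formula for each type. The unit index is $1$, so that $h_K=h_F^2/3$, for $\sim c_\alpha X/(\log X)^{1/3}$ cube-free $n\le X$. A primitive cube root of unity is the norm of a unit of $K$ for $45.36\ldots\%$ of those $n$ for which it is a norm at all.
\end{abstract}

\maketitle

\section{Introduction}

Let $n>1$ be cube-free and let $\omega$ be a primitive cube root of unity.
Put $F=\BQ(\sqrt[3]{n})$, $k=\BQ(\omega)$ and $K=Fk$.
The units of the proper subfields of $K$ generate a subgroup of the unit group $E_K$, whose index we call $q$.
Barrucand and Cohn \cite[Theorems 12.1, 14.1]{BaC71} proved that $q\in\{1,3\}$ and that the class numbers satisfy
\begin{equation}\label{eq:BC}
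h_K=\frac q3\,h_F^2.
\end{equation}
In the current form of their classification (see \cite[\S2.1]{AMITA20}), $n$ has \emph{type $\alpha$} if $q=1$, \emph{type $\gamma$} if $\omega\in\bfN_{K/k}E_K$ (which forces $q=3$), and \emph{type $\beta$} otherwise.
Let $N_\alpha(X)$, $N_\beta(X)$, $N_\gamma(X)$ count the $n\le X$ of each type.

Let $t(n)$ be the number of primes $p\not\equiv1\bmod 3$ that are totally ramified in $F$.
Let $\CD$ be the set of $n$ all of whose prime factors are $3$ or $\equiv\pm1\bmod 9$.
By Hasse's norm theorem, $n\in\CD$ if and only if $\omega\in\bfN_{K/k}K^\times$.
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\kappa=\prod_{j\ge1}(1-3^{1-2j})$. As $X\to\infty$, with $n$ running over cube-free integers,
\begin{align*}
N_\alpha(X)&\sim\frac73\sum_{n\le X}3^{-t(n)}\sim\frac{c_\alpha X}{(\log X)^{1/3}},\\
N_\gamma(X)&\sim\frac{2-\kappa}{3}\,\#\{n\in\CD:n\le X\}\sim\frac{c_\gamma X}{(\log X)^{2/3}},
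\end{align*}
and hence $N_\beta(X)\sim X/\zeta(3)$.
\end{theorem}

Here $(2-\kappa)/3=0.45366\ldots$. The second equivalence in each line is the Selberg--Delange theorem \cite[Chapter II.5]{Ten15}, which gives
\begin{align*}
c_\alpha&=\frac{133}{81\,\Gamma(2/3)}\prod_p\Bigl(1-\frac1p\Bigr)^{2/3}\Bigl(1+g_\alpha(p)\frac{p+1}{p^2}\Bigr),\\
c_\gamma&=\frac{2-\kappa}{3\,\Gamma(1/3)}\prod_p\Bigl(1-\frac1p\Bigr)^{1/3}\Bigl(1+g_\gamma(p)\frac{p+1}{p^2}\Bigr),
\end{align*}
where $g_\alpha(p)=0,1,\frac13$ for $p\equiv0,1,2\bmod3$ and $g_\gamma$ is the indicator function of $\CD$.

To our knowledge, not even the orders of magnitude of $N_\alpha$ and $N_\gamma$ appear in the literature. The closest earlier results are these.
\begin{enumerate}
\item A prime $p\equiv2\bmod3$ never has type $\alpha$, by \eqref{eq:BC} and \cite{Hon71}. A prime $p\equiv4,7\bmod9$ has type $\alpha$ exactly when $3$ is not a cube modulo $p$. The last case of this is due to Li and Zhang \cite{LiZ22}.
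\item Among pure cubic fields with radicand below $10^6$, the types $\alpha,\beta,\gamma$ have frequencies $19.76\%$, $76.78\%$, $3.46\%$; see \cite{AMITA20}, and \cite{Wil82} for earlier tables.
\item The quadratic analogue of type $\gamma$ is the solubility of the negative Pell equation. Stevenhagen \cite{Ste93} conjectured its density, Fouvry and Kl\"uners \cite{FoK10} found the order of magnitude, and Koymans and Pagano \cite{KoP22} proved the conjecture.
\item Knight and Xiao \cite{KnX19} studied units of norm $\omega$ for radicands in $\BZ[\omega]$. Rational radicands have density zero in that family.
\end{enumerate}

Theorem~\ref{thm:main} has a consequence for class numbers and one for norm equations.
By \eqref{eq:BC}, the equality $h_K=h_F^2$ holds for almost all $n$, and it fails for $\sim c_\alpha X/(\log X)^{1/3}$ values $n\le X$.
Next, write $n=ab^2$ with $ab$ square-free and let $f$ be the product of the totally ramified primes.
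Type $\beta$ means that $\bfN_{F/\BQ}(x)=d$ is soluble in integers $x$ of $F$ for some positive $d\mid f^2$ other than $1,ab^2,a^2b$; see \cite{BaC71,Wil82}.
So almost every pure cubic field has such a principal factor, and the exceptions obey the same asymptotic formula.

We present the $3$-class group of $K$ by a matrix of Milnor numbers, following Koch \cite{Koc02} and Morishita \cite{Mor04,HMM06}.
Comparing radicands along cubes, so that alternating sums become Frobenius symbols, is Smith's idea \cite{Smi17}.
Higher reciprocity laws were brought into his method in \cite{KoP22}.
A first kernel of unbounded dimension, followed by an alternating pairing, was treated for elliptic curves by Koymans and Smith \cite{KoS24}.
The new feature here is that all Milnor numbers come from one fixed presentation of the maximal pro-$3$ Galois group of $k$.
They are then defined for all tuples of primes, and Cauchy--Schwarz gives savings $\exp(-(\log X)^c)$ at every level.
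This is enough to work inside the rare event that type $\alpha$ requires.
The method needs many prime factors and gives no density for prime radicands.

\section{The proof}

\subsection{Koch's presentation and Milnor numbers}

Put $\lambda=\omega^2-\omega$ and $\fl=(\lambda)$. Then $\lambda^2=-3$, $\ov\lambda=-\lambda$ and $\omega^j-1\equiv j\lambda\bmod\lambda^2$.
Let $\CG$ be the Galois group of the maximal pro-$3$ extension of $k$, and let $\iota$ be a complex conjugation, acting on $\CG$ by conjugation.
Write $\chi_a$ for the cubic Kummer character of $a$, and $[g,h]=ghg^{-1}h^{-1}$.
For a prime $v$ of $k$, let $\CG_v$ be the corresponding group of $k_v$. A choice of place gives a map $\CG_v\to\CG$.
We recall the structure of $\CG_v$ from \cite[Chapter 10]{Koc02} and \cite[\S\S3.9, 7.5]{NSW08}.

For every $v$, let $\sigma_v$ lift the Frobenius, and let $\tau_v$ be an inertia element with $\chi_a(\tau_v)=\omega^{v(a)}$ for $a\in k_v^\times$.
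If $v\ne\fl$, these generate $\CG_v$, with the single relation $r_v=\tau_v^{\bfN v-1}[\tau_v,\sigma_v]$.

The group $k_\fl^\times/k_\fl^{\times3}$ has a basis $3,u,\omega,4$, where $k_\fl(\sqrt[3]u)$ is unramified.
The Hilbert symbol pairs $3$ with $u$ and $\omega$ with $4$, and is trivial on the other pairs.
We take generators $\tau_\fl,\sigma_\fl,\tau_0,\sigma_0$ of $\CG_\fl$ dual to this basis up to inversion.
We require that $\tau_0,\sigma_0$ lie in the inertia group, that $\chi_\omega(\tau_0)=\omega$, and that $\sigma_0$ correspond to $\omega$ under local class field theory.
The inertia group is normally generated by $\tau_\fl,\tau_0,\sigma_0$.
The abelianization and the cup product show that the single relation can be written as
\begin{equation}\label{eq:wild}
r_\fl\equiv\sigma_0^{3\nu}[\tau_\fl,\sigma_\fl][\tau_0,\sigma_0]^{\pm1},\qquad \nu\in\BZ_3^\times,
\end{equation}
modulo triple commutators and cubes of commutators.

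Since $k$ has class number one, $\tau_0$ and the $\tau_v$ generate $\CG$ minimally.
Write $\CG=\Phi/\CR$, with $\Phi$ the free pro-$3$ group on these generators.
Choose lifts $W_v,W_0\in\Phi$ of $\sigma_v,\sigma_0$ once and for all.
Substituting them, we regard each $r_v$ as an element of $\CR$.
We make all choices so that $\iota$ acts on $\Phi$ with
\begin{equation}\label{eq:iota}
\iota\tau_v=\tau_{\ov v}^{-1},\qquad \iota W_v=W_{\ov v},\qquad \iota\tau_0=\tau_0,\qquad \iota W_0=W_0^{-1}.
\end{equation}
For $v\ne\ov v$ this is done by transporting the choices with $\iota$.
For $v=\ov v$ we pick a place fixed by $\iota$, which exists because all involutions of $\CG\rtimes\langle\iota\rangle$ are conjugate.
Each remaining choice is made in a coset of a pro-$3$ group, and an involution of such a coset has a fixed point.

The \emph{Milnor numbers} $\mu(\fq_1\cdots\fq_j;v)\in\BZ_3$ are defined by the Magnus expansion
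\[W_v=1+\sum_{j\ge1}\ \sum_{\fq_1,\dots,\fq_j}\mu(\fq_1\cdots\fq_j;v)(\tau_{\fq_1}-1)\cdots(\tau_{\fq_j}-1),\]
where $v$ and the $\fq_i$ are primes or the symbol $0$.

\begin{lemma}\label{lem:rec}
(1) We have $\prod_vr_v\in\CR^3[\CR,\Phi]$, and the $r_v$ with $v\neq\fl$ generate $\CR$ as a closed normal subgroup.

(2) For primes $\fp\ne\fq$ we have $\mu(\fq;\fp)\equiv\mu(\fp;\fq)\equiv-\mu(\ov\fq;\ov\fp)\bmod 3$.
Also $\mu(\fl;0)\equiv0$, and $\mu(\fq;0)\equiv\pm(\bfN\fq-1)/3$ for $\fq\ne\fl$, with a fixed sign.
\end{lemma}

\begin{proof}
The group $\CR/\CR^3[\CR,\Phi]$ is dual to $H^2(\CG,\BF_3)$, which embeds in the Brauer group of $k$.
Up to one common sign, evaluation at $r_v$ is the local invariant at $v$. One checks this on the cup product of $\chi_a$ with the unramified character.
The invariants of a global class determine it and have sum zero. This gives (1).

Taking the coefficient of $(\tau_\fp-1)(\tau_\fq-1)$ in (1) gives the first congruence of (2), and \eqref{eq:iota} gives the second.
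If $\pi$ generates $\fq$ and $\chi_\pi(\tau_0)=1$, then $\omega^{\mu(\fq;v)}=\chi_\pi(\sigma_v)$.
For $v=0$ this is the Hilbert symbol $(\pi,\omega)_\fl^{\pm1}$, which the product formula evaluates.
\end{proof}

\subsection{A matrix for the class group}

Assume that $n$ has a prime factor $\equiv2\bmod3$. We use the following notation:
\begin{itemize}
\item $l$ is the largest such factor, and $\CO=\BZ_3[\omega]$;
\item $S$ is the set of primes of $k$ dividing $n$, and $S'=S\setminus\{(l)\}$;
\item $n_\fq=v_\fq(n)$, which is prime to $3$ for $\fq\in S$, and $\chi=\chi_n$;
\item $\CO^{S'}$ is identified with $\{c\in\CO^S:c_l=0\}$;
\item $A_K$ is the $3$-class group of $K$, an $\CO$-module through $\chi$.
\end{itemize}
For $c\in\CO^{S'}$ define a representation $\rho_c$ of $\Phi$ by
\[\rho_c(\tau_\fq)=1+(\omega^{n_\fq}-1)\,(\ov{c_\fq},1,0)^{T}(0,1,c_\fq)\qquad(\fq\in S),\]
sending the other generators to $1$. For $w\in\Phi$ it has the shape
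\[\rho_c(w)=\begin{pmatrix}1&-\chi(w)\ov{\xi(w)}&h(w)\\0&\chi(w)&\xi(w)\\0&0&1\end{pmatrix}.\]
For $w=W_v$ we write $\xi_v(c)$ and $h_v(c)$. Then
\begin{equation}\label{eq:expand}
\bigl(\chi(W_v)-1,\ \xi_v(c),\ h_v(c)\bigr)=\sum\mu(\fq_1\cdots\fq_j;v)\prod_{i=1}^j(\omega^{n_{\fq_i}}-1)\cdot\bigl(1,\ c_{\fq_j},\ \ov{c_{\fq_1}}c_{\fq_j}\bigr),
\end{equation}
summed over non-empty words in $S$. A word of length $j$ contributes a multiple of $\lambda^j$.
For $\fp\in S$ put
\[M_\fp(c)=\lambda^{-1}\bigl(\xi_\fp(c)-(\chi(W_\fp)-1)c_\fp\bigr).\]
We define a lattice $\CL$ and a set $\Sigma$ of rows in three cases.
\begin{itemize}
\item[I.] $n\in\CD$. Put $\CL=\CO^{S'}$, $\Sigma=S'\cup\{\infty\}$ and $M_\infty=\lambda^{-2}\xi_0$. This form is integral by Lemma~\ref{lem:rec}(2).
\item[II.] $n\equiv\pm2,\pm4\bmod9$, so that $\chi(W_0)\ne1$. Take the same $\CL$ and $\Sigma$, with
\[M_\infty=\lambda^{-1}\Bigl(\xi_\fl-\frac{\chi(W_\fl)-1}{\chi(W_0)-1}\,\xi_0\Bigr).\]
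\item[III.] All other $n$. Put $\Sigma=S'$, and let $\CL\subset\CO^{S'}$ be the kernel of
\[z(c)=\lambda^{-1}\bigl(\xi_0(c)-(\chi(W_0)-1)c_\fl\bigr).\]
If $3\nmid n$, then $\chi(W_0)=1$ and the last term is absent. By Lemma~\ref{lem:rec}(2), $z\not\equiv0\bmod\lambda$.
\end{itemize}
In each case $M=(M_\fp)_{\fp\in\Sigma}$ maps $\CL$ to $\CO^\Sigma$, and $|\Sigma|=\operatorname{rank}\CL+1$.

\begin{proposition}\label{prop:matrix}
We have $A_K\cong\CL^\vee/\sum_{\fp\in\Sigma}\CO\lambda M_\fp$, and the prime of $K$ above $\fp\in S$ has class $M_\fp$.
On $\CL$, the form $M_l$ is an $\CO$-combination of the $M_\fp$ $(\fp\in S')$ and, in cases I and II, of $\lambda M_\infty$.
\end{proposition}

\begin{proof}
Divide $\CG$ by the intersections of the inertia groups with $\ker\chi$.
The quotient is the Galois group over $k$ of the maximal unramified pro-$3$ extension of $K$.
It has generators $\tau_\fp$ and relations $\tau_\fp^3$, $[\tau_\fp,W_\fp]$ for $\fp\in S$, together with
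\[\text{I: } W_0;\qquad\text{II: } W_0^3,\ [W_0,W_\fl];\qquad\text{III: } W_0\tau_\fl^{\,j}\in\ker\chi.\]
Here $\tau_\fl=1$ if $3\nmid n$, and all $r_v$ are consequences of these relations.

In the free pro-$3$ product of the groups $\langle\tau_\fp\mid\tau_\fp^3\rangle$, the abelianization of $\ker\chi$ is an $\CO$-module generated by the $\tau_\fp^{n_\fp}\tau_l^{-n_l}$ with $\fp\in S'$.
The map $\lambda^{-1}\xi$ sends these to unit multiples of the coordinates $c_\fp$, so it is an isomorphism onto $(\CO^{S'})^\vee$.
Up to units, it sends $[\tau_\fp,W_\fp]$ to $\lambda M_\fp$, and the remaining relations to $\lambda M_\infty$, to $0$ and $\lambda M_\infty$, and to $z$ respectively.
It sends the Frobenius element $W_\fp\tau_\fp^{\,j}\in\ker\chi$ to $M_\fp$.
Finally, $(\sqrt[3]n)$ is principal, so $\sum_{\fp\in S}n_\fp M_\fp$ lies in the module of relations.
This proves the claim about $M_l$ and makes the relation $\lambda M_l$ redundant.
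\end{proof}

Put $n_\infty=1$ and $M(c,c')=\sum_{\fp\in\Sigma}n_\fp c'_\fp M_\fp(c)$. For $m\ge0$ let
\begin{align*}
V_m&=\{c\bmod\lambda: c\in\CL,\ Mc\equiv0\bmod\lambda^m\}\subset\BF_3^{S'}\subset\BF_3^\Sigma,\\
U_m&=\{c'\bmod\lambda: c'\in\CO^\Sigma,\ M(\CL,c')\equiv0\bmod\lambda^m\}\subset\BF_3^\Sigma.
\end{align*}
By the Smith normal form, $\lambda^{-m}M(c,c')\bmod\lambda$ is a well defined pairing $\pair_m$ on $V_m\times U_m$, with kernels $V_{m+1}$ and $U_{m+1}$.
As $A_K$ is finite, for large $m$ we have $V_m=0$, and $U_m$ is a line $U_\infty$.

Put $c^*_\fp=\ov{c_{\ov\fp}}$, with $\ov\infty=\infty$.
Then $\ov{\rho_c(w)}=\rho_{c^*}(\iota w)$, so \eqref{eq:iota} gives $\CL^*=\CL$ and $(Mc)^*=-Mc^*$.
Thus $V_m$ and $U_m$ split into eigenspaces $V_m^\pm$ and $U_m^\pm$, whose elements we call \emph{even} and \emph{odd}, and
\begin{equation}\label{eq:parity}
\langle V_m^\epsilon,U_m^{\epsilon'}\rangle_m=0\quad\text{unless }\epsilon\epsilon'=(-1)^{m+1}.
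\end{equation}
For $c,c'\in\CO^{S'}$, Lemma~\ref{lem:rec}(2) gives
\begin{equation}\label{eq:sym}
M(c,c')\equiv-\sum_{\{\fp,\fq\}\subset S}\mu(\fq;\fp)n_\fp n_\fq(c_\fp-c_\fq)(c'_\fp-c'_\fq)\bmod\lambda .
\end{equation}
This is symmetric, so $V_1\subset U_1$.

\begin{lemma}\label{lem:types}
(1) The type is $\alpha$ if and only if $U_\infty$ is odd.

(2) In case I, the type is $\gamma$ if and only if $U_\infty\not\subset\BF_3^{S'}$.
\end{lemma}

\begin{proof}
(1) Let $\varrho_m$ be the rank of $\pair_m$. Then $v_3(h_K)=\sum(m+1)\varrho_m$.
By \eqref{eq:BC}, $q=1$ if and only if $\sum_{m\text{ even}}\varrho_m$ is odd.
The integer $\dim U_m^--\dim V_m^-$ is $0$ for $m=0$.
By \eqref{eq:parity}, passing from $m$ to $m+1$ leaves it unchanged if $m$ is odd, and changes it by $\varrho_m$ modulo $2$ if $m$ is even.
Its final value is $\dim U_\infty^-$.

(2) By Chevalley's theory of ambiguous classes, the quotient of $A_K[\lambda]$ by the classes of the ramified primes is $(E_k\cap\bfN K^\times)/\bfN E_K$.
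So the type is $\gamma$ exactly when this quotient is trivial.
By Proposition~\ref{prop:matrix}, $A_K[\lambda]$ is generated by the $M_\fp$ with $\fp\in\Sigma$, and the condition becomes $M_\infty\in\sum_{\fp\in S'}\CO M_\fp+\CO\lambda M_\infty$.
This says that the primitive relation among the rows has a unit coefficient at $\infty$.
\end{proof}

Reciprocity also determines the diagonal values of the pairings of odd level. Put
\[H(c)=h_0(c)+\chi(W_0)\,\frac{\ov{\xi_0(c)}\,\xi_0(c)}{\chi(W_0)-1},\]
omitting the second term if $\chi(W_0)=1$.

\begin{lemma}\label{lem:diag}
If $m$ is odd, $c\in\CL$ and $Mc\equiv0\bmod\lambda^m$, then
\[M(c,c)\equiv-\nu H(c)\bmod\lambda^{m+1}.\]
\end{lemma}

\begin{proof}
Reduce $\rho_c$ modulo $\lambda^{m+3}$. Its image is trivial modulo $\lambda$, so elements with $\chi=1$ and $\xi\equiv0\bmod\lambda^{m+2}$ are central.
This applies to all the relations listed in the proof of Proposition~\ref{prop:matrix}.

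Let $\fp\in S$ and $g=W_\fp\tau_\fp^{\,j}\in\ker\chi$.
Then $\xi(g)=\lambda M_\fp(c)$ is divisible by $\lambda^{m+1}$, and $\ov{\xi(g)}\equiv\xi(g)\bmod\lambda^{m+2}$ because $m+1$ is even.
Multiplying out $[\tau_\fp,W_\fp]=[\tau_\fp,g]$ gives
\[h([\tau_\fp,W_\fp])\equiv(\omega^{n_\fp}-1)\ov{c_\fp}\,\xi(g)+(1-\omega^{-n_\fp})c_\fp\ov{\xi(g)}\equiv2\lambda^2n_\fp c_\fp M_\fp(c).\]
In particular these commutators have order dividing $3$.
By Lemma~\ref{lem:rec}(1), $\rho_c(\CR)$ is central and killed by $3$, and $\prod_v\rho_c(r_v)=1$.

The images of $\tau_\fl,W_\fl,W_0$ have central commutators. These are killed by $3$, since $\tau_\fl^3$ and $W_0^3$ are central.
So \eqref{eq:wild} gives $\rho_c(r_\fl)=\rho_c(W_0^{3\nu}[\tau_\fl,W_\fl])$.
As $h(W_0^3)\equiv3H(c)$, the corner entry of the product formula reads $2\lambda^2M(c,c)+3\nu H(c)\equiv0$. Now divide by $\lambda^2=-3$.
\end{proof}

Let $Q=\lambda^{-1}H\bmod\lambda$, a quadratic form on $\BF_3^{S'}$. Lemma~\ref{lem:diag} gives
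\begin{equation}\label{eq:Q}
\langle x,x\rangle_1=-\nu Q(x)\qquad(x\in V_1).
\end{equation}
In case I, $Q=0$. In general $Q(x)=\sum\mu(\fq;0)n_\fq x_\fq^2$, up to a multiple of the square of a linear form that vanishes on odd vectors.

\subsection{Equidistribution of Milnor numbers}

Put $\varepsilon=10^{-3}$, $L=\log\log X$, $\delta=1/\log X$ and $T_0=\exp((\log X)^\varepsilon)$.
A quantity is \emph{negligible} if it is $O(\exp(-(\log X)^c))$ for some $c>0$, with constants depending only on the level ($m$ or $d$ below).
It remains negligible after multiplication by $\exp(O(L^2))$.

A \emph{box} consists of the integers $n_0\prod p_i$, where $n_0$ is a fixed cube-free integer with prime factors $\le T_0$, and $p_i$ runs over the primes of a fixed class modulo $9$ in $(T_i,(1+\delta)T_i]$.
The $T_i$ are distinct terms of the sequence $T_0(1+\delta)^j$, $j\ge0$.
We only use boxes contained in $[1,X]$ with at most $10L$ prime factors.
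They are disjoint and cover all but $O(XL/\log X)$ cube-free $n\le X$.
Indeed, any other $n$ has more than $10L$ prime factors, or exceeds $X(1+\delta)^{-10L}$, or is divisible by some $pp'$ with $T_0<p\le p'\le(1+\delta)p$.

We give indices to the primes of $n_0$ as well, and choose a prime $\fp_i$ of $k$ above each $p_i$, at random if $p_i$ varies.
This identifies the sets $S$ throughout the box. The $n_\fq$ and the case I, II or III are constant on it.
Probabilities and the mean $\BE$ refer to the uniform measure on the tuples $(\fp_i)$.
An index is \emph{small} if $p_i\mid n_0$ or $\log T_i\le(\log X)^{2\varepsilon}$.
Let $r$, $r_0$ and $s$ be the numbers of all, small and split indices, and let $t=t(n)$.

We use the following form of Chebotarev's theorem.
Let $\Omega\supset k(\sqrt[3]\omega)$ be a $3$-extension of $k$ of bounded degree, Galois over $\BQ$. Suppose that
\begin{equation}\label{eq:cheb}
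\log T\ge(\log X)^{2\varepsilon},\qquad\log|\mathrm{disc}\,\Omega|\ll L(\log X)^{-\varepsilon}\log T.
\end{equation}
Then, over any subfield of $\Omega$, the Frobenius classes of the primes with norm in $(T,(1+\delta)T]$ are equidistributed with negligible error.
This follows from \cite[Theorem 1.1]{ThZ19}. There is no exceptional zero, by \cite[Theorem 3]{Sta74}, because $k$ is the only quadratic subfield of $\Omega$.

\begin{lemma}\label{lem:bilinear}
For split $p_i\mid n$ and $p_j\mid3n$ with $j\ne i$, let $a_{ij}=\sum_{\fq\mid p_j}\mu(\fq;\fp_i)\in\BF_3$, and regard the prime $3$ as small.
Up to negligible error, the $a_{ij}$ with $i,j$ not both small are uniform, independent, and independent of the remaining ones.
\end{lemma}

\begin{proof}
We bound the mean of a character $\omega^{\sum u_{ij}a_{ij}}$ that involves one of these entries.
Suppose $p_i<p_j$ and $(u_{ij},u_{ji})\neq0$.
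By Lemma~\ref{lem:rec}(2), this pair contributes $\chi_b(\sigma_{\fp_j})$, where $b$ is composed of primes above $p_i$ and $(b)$ is not a cube.
If $p_j$ is inert, this is a cubic Dirichlet character of $p_j$, ramified at $p_i$.

Suppose that some such pair consists of two varying primes.
The characters $\psi_{\fp_i}$ obtained have modulus $9p_i$, and they are distinct for distinct $p_i$.
Counting in residue classes and duality give the crude large sieve
\[\sum_{\fp_i}\Bigl|\sum_{\bfN\fm\le Y}b_\fm\psi_{\fp_i}(\fm)\Bigr|^2\ll\bigl(Y+T_i^{O(1)}Y^{1/2}\bigr)\sum|b_\fm|^2.\]
If $p_j$ is inert, $\fm$ runs instead over the positive integers up to $Y$.
Apply this to the $j_0$-th power of the sum over $\fp_j$, for a large constant $j_0$.
H\"older's inequality then bounds the mean by $O(T_i^{-1/(2j_0)}(\log X)^{3})$.

Otherwise the character is a product of functions of one prime each.
For some index $j$ that is not small, the factor is a character $\chi_b(\sigma_{\fp_j})$ as above, with $b$ composed of primes dividing $3n_0$.
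Its mean is negligible by Chebotarev's theorem.
\end{proof}

Let $C$ be the set of indices with $(\log X)^{2\varepsilon}<\log T_i\le(\log X)^{1-2\varepsilon}$.
Call a box \emph{typical} if
\begin{itemize}
\item $\log l>(\log X)^{1-\varepsilon}$, and at most $4\varepsilon L$ indices lie outside $C$;
\item in case I, each class $\pm1\bmod9$ contains $(\frac16+o(1))L$ of the $p_i$;
\item in cases II and III, each class $1,4,7\bmod 9$ contains $(\frac16+o(1))L$ of them, and each class $2,5,8\bmod9$ contains $(\frac1{18}+o(1))L$.
\end{itemize}
Here $o(1)$ tends to zero slowly.
Apply the standard upper bound for sums of non-negative multiplicative functions \cite[Chapter III.3]{Ten15} to exponentials of these counts.
It shows that the other $n$ make up a proportion $o(1)$ of $\CD\cap[1,X]$, and also of $\sum_{n\le X}3^{-t(n)}$.

Fix a typical box and a set $I$ of $d\ge3$ indices, consisting of the index of $l$ and $d-1$ elements of $C$.
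A function has \emph{lower order} if it is a product of functions bounded by $1$, each independent of some $\fp_i$ with $i\in I$.
Applying Cauchy--Schwarz $d$ times gives the box inequality
\begin{equation}\label{eq:box}
|\BE\,\Theta G|^{2^d}\le\BE\prod_{\text{vertices}}\Theta^{\pm}\qquad(G\text{ of lower order}).
\end{equation}
The right side averages over the cubes $\prod_{i\in I}\{\fp_i,\fp_i'\}$, and $\Theta$ is conjugated at alternate vertices.

Take a non-commuting letter $Z_a$ for each $a\in S$ above $I$, and one more letter $Z_0$ of index $0$.
Let $\iota Z_a=-Z_{\ov a}$ and $\iota Z_0=Z_0$.
A monomial is \emph{multilinear} in a set of indices if it has one letter of each of these indices and no other letters. Put
\[B_a=\sum_w\mu(w;a)\,w,\qquad B_0=\sum_w\mu(w;0)\,w\pmod 3.\]
In $B_0$ the monomial $w$ is multilinear in $I$. In $B_a$ it is multilinear in $I$ without the index of $a$.
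Write $\tr$ for the class of a polynomial modulo cyclic permutations of its monomials.
A multilinear class $\CT$ has derivatives $\partial_a\CT$, defined for each index $i$ by $\CT=\sum_{a\text{ of index }i}\tr(\partial_a\CT\cdot Z_a)$.
We call $\CT$ a \emph{tree} if it is a sum of terms $\tr(YZ_a)$ with $Y$ a Lie polynomial.
Since $\tr([Y,Y']Y'')=\tr(Y[Y',Y''])$, all derivatives of a tree are Lie polynomials.

\begin{proposition}\label{prop:milnor}
Let $f=\sum_a\ell_a(B_a)+\ell_0(B_0)$, where $\ell_a,\ell_0$ are $\BF_3$-linear forms. Assume one of the following:
\begin{itemize}
\item[(i)] we are in case I, and $\ell_0(Y)\ne0$ for a Lie polynomial $Y$, multilinear in $I$, with $\iota Y=-Y$;
\item[(ii)] $\ell_0=0$, and $\sum_a\ell_a(\partial_a\CT)\ne0$ for a tree $\CT$, multilinear in $I$, with $\iota\CT=-\CT$.
\end{itemize}
Then $\BE\,\omega^fG$ is negligible for every $G$ of lower order.
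\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rec}(1), there is a relation $\sum_vg_vr_v=0$ in $\CR/\CR^3[\CR,\CR]$, with $g_v\in\BF_3[[\Phi]]$ of augmentation $1$.
Let $g(v)$ be the coefficient of $\tau_0-1$ in $g_v$.
Partition the box into boundedly many \emph{cells}, by prescribing the $g(a)$ and the residues modulo $3$ of certain $\mu(w;v)$.
We take all those for which $v$ is $0$, $\fl$ or a prime above $I$, the word $w$ has no repeated index, and some index of $I$ occurs in neither $w$ nor $v$.
The indicator of a cell has lower order.
By \eqref{eq:box}, it suffices to bound the mean of $\omega^{\Delta f}$ times the indicator that the cube lies in a given cell. Here $\Delta$ is the alternating sum over the cube.
Cubes with some $p_i=p_i'$ are negligible.

We first attach a representation to such a cube.
Work in the $\BF_3$-algebra on our letters modulo all monomials with a repeated index. Under (ii), set $Z_0=0$.
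Write $a'$ for the prime corresponding to $a$ on the opposite face.
Define $\rho$ on $\Phi$ by
\[\rho(\tau_a)=1+Z_a,\qquad\rho(\tau_{a'})=1-Z_a,\qquad\rho(\tau_0)=1+Z_0,\]
sending the other generators to $1$.
The coefficients of $\rho(W_v)$ are alternating sums of Milnor numbers, and these sums vanish when their terms are prescribed by the cell.
Under (i), the coefficient of $Z_0$ alone also vanishes for $v=a,a',0,\fl$, since $\chi_\omega(\sigma_v)=1$.
So $\rho(W_a)\equiv1+P_a$ modulo letters of the index of $a$, where every monomial of $P_a$ contains all the other indices of $I$.
The same holds for $a'$, with a polynomial $P_a'$.

Let $J$ be spanned by the monomials containing all indices of $I$. Then $\rho(W_0)$ and $\rho(W_\fl)$ lie in $1+J$. With \eqref{eq:wild} we get
\[\rho(r_a)=1+[Z_a,P_a],\qquad\rho(r_{a'})=1-[Z_a,P'_a],\qquad\rho(r_\fl)=1\pm[Z_0,\Delta B_0],\]
and $\rho(r_v)=1$ otherwise. Thus $\rho(\CR)\subset1+J$.
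Write $P_a-P_a'=\Delta B_a+E_a$, where $E_a$ is the part containing $Z_0$.
Since $g_v$ acts on $J$ as $1+g(v)\operatorname{ad}Z_0$, the relation gives
\[\sum_a[Z_a,\Delta B_a]=0,\qquad\sum_a[Z_a,E_a]+\Bigl[Z_0,\ \pm\Delta B_0+\sum_ag(a)[Z_a,\Delta B_a]\Bigr]=0.\]
Comparing coefficients, a multilinear identity $\sum[Z_a,G_a]=0$ says that the $G_a$ are the derivatives of a single class. Therefore
\[\Delta B_a=\partial_a\tr(\Delta B_lZ_l),\qquad\pm\Delta B_0=\partial_0\tr(E_lZ_l)-\sum_ag(a)[Z_a,\Delta B_a].\]
Hence $\Delta f=\Lambda(P_l)-\Lambda(P_l')$, for a linear form $\Lambda$ depending only on the cell.
Put $Y_1=\partial_l\tr(YZ_0)$ under (i), and $Y_1=\partial_l\CT$ under (ii).
Then $Y_1$ is a Lie polynomial with $\iota Y_1=Y_1$ and $\Lambda(Y_1)\ne0$.

Next we interpret $P_l$ as a Frobenius element.
Let $y$ denote the $d-1$ pairs $(\fp_i,\fp_i')$ other than $(l,l')$, and let $\rho_y$ be $\rho$ with $Z_l=0$.
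It kills $\CR$ and commutes with $\iota$, so it extends to $\CG\rtimes\langle\iota\rangle$, with values in the semidirect product by $\langle\iota\rangle$.
Let $\Omega_0$ be the real subfield of $k(\sqrt[3]\omega)$ under (i), and $\BQ$ under (ii).
Both $\rho_y(\sigma_l)=1+P_l$ and $1+Y_1$ are central in the image of $\Gal(\ov\BQ/\Omega_0)$.
For arbitrary $y$, and a prime $\fq\mid l$ of $\Omega_0$ with Frobenius $\phi$, put
\[\Theta(y,\fq)=\omega^{\Lambda(\rho_y(\phi^2)-1)}\]
if $\rho_y$ kills $\CR$ and $\rho_y(\phi^2)$ is central in that image. Otherwise put $\Theta=0$.
This depends only on the class of $\phi$.
On our cubes it equals $\omega^{\Lambda(P_l)}$ when $\fq$ lies below the chosen place.

Fix $l'$, and regard the $d-1$ pairs in $y$ and the prime $\fq$ as $d$ new variables.
The cell conditions, the factor involving $P_l'$, and the condition that $\fq$ lie below the chosen place all have lower order in them.
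A second use of \eqref{eq:box} reduces us to the mean over $\fq$ of
\[\prod_{\eta\in\{0,1\}^{d-1}}\Theta^\pm(y^\eta,\fq),\]
where the $y^\eta$ form a cube built from $4(d-1)$ distinct rational primes.
We may assume that every $\rho_{y^\eta}$ kills $\CR$.
Together with $\chi_\omega$, these representations cut out a field $\Omega$ satisfying \eqref{eq:cheb} for the interval of $l$.

In $Y_1$, replace sums by products, brackets by group commutators, and $Z_a$ by the generator $\tau_a$ belonging to $y^0$.
We obtain $\tilde Y\in[\Phi,\Phi]$ with $\rho_{y^0}(\tilde Y)=1+Y_1$, and $\rho_{y^\eta}(\tilde Y)=1$ for $\eta\ne0$.
Replacing $\phi$ by $\tilde Y\phi$ preserves the class modulo $9$ and multiplies the product by $\omega^{2\Lambda(Y_1)}\neq1$.
So the product has mean zero on the relevant coset of the Galois group, and Chebotarev's theorem finishes the proof.
\end{proof}

\subsection{The distribution of the pairings}

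For an even vector $c\in\BF_3^{S'}$ and a split index $i$, put
\[(Rc)_i=M_{\fp_i}(c)\bmod\lambda=\sum_{j\ne i}a_{ij}n_j(c_j-c_i),\]
where $n_j$ and $c_j$ are the values at $\fp_j$.
The even vectors form a space of dimension $r-1$.
By Lemma~\ref{lem:bilinear}, the rows $R_i$ with $i$ not small are independent uniform linear forms on it.
For odd $x$ we have $M(c,x)\equiv2\sum n_ix_i(Rc)_i\bmod\lambda$.

A \emph{witness} is a pair $(x,a)$, with $x\ne0$ odd and $a\in\BF_3$, such that $M(c,x)\equiv az(c)\bmod\lambda$ for all even $c$. In cases I and II we require $a=0$.
A witness exists if and only if $U_1^-\ne0$. By Lemma~\ref{lem:types}, this is necessary for type $\alpha$.
If $x$ is not supported on small indices, a given pair is a witness with probability $3^{1-r}$. Otherwise the probability is at most $3^{1+r_0-r}$.
We have $t=r-s+1$ in case II, and $t=r-s$ otherwise.
So on any box in case II or III, the expected number of witnesses up to sign is, with negligible error,
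\begin{equation}\label{eq:witness}
\tfrac92\,3^{-t}\bigl(1+O(\min(1,3^{r_0-s}))\bigr)+O(3^{2r_0-r}).
\end{equation}

Call a $*$-stable subspace of $\BF_3^\Sigma$ \emph{spread} if none of its non-zero vectors is constant on the primes above $C\setminus\{i\}$, for any $i$.

\begin{proposition}\label{prop:first}
Fix a typical box.

(1) In case I, with probability $1-o(1)$, the space $U_1$ is even, and $V_1=U_1\cap\BF_3^{S'}$ is spread and has dimension $t-1$.

(2) In cases II and III, a witness exists with probability $(\frac92+o(1))3^{-t}$. Conditionally on this, the following hold with probability $1-o(1)$:
\begin{itemize}
\item[(a)] $U_1^-$ is a line $\BF_3x_0$, and $U_1$ is spread;
\item[(b)] the rank of $Q$ on $V_1^+$ is at least $L/10$;
\item[(c)] if $x_0\in V_1$ and $Q(x_0)=0$, there is an even $y\notin U_1$ such that $U_1+\BF_3y$ is spread and $Q(x_0+x)-Q(x)\equiv2M(x,y)\bmod\lambda$ for all odd $x$.
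\end{itemize}
In the limit, $e=\dim V_1^-$ is $1$ with probability $1/3$ and $0$ otherwise, and $Q(x_0)$ is uniform and independent of $e$.
\end{proposition}

\begin{proof}
(1) The expected number of witnesses is $o(1)$. If there is none, $R$ has rank $s$ and $V_1=\ker R$.
At most $3^{5\varepsilon L}$ even vectors are constant above some $C\setminus\{i\}$.
Each non-zero one lies in $\ker R$ with probability at most $3^{r_0-s}$.

(2) Condition on a given $(x_0,a)$ being a witness, where $x_0$ is non-zero at an index $i_0$ that is not small.
This determines $R_{i_0}$ and leaves the law of the other rows unchanged.
A second, independent witness can be taken to vanish at $i_0$, so one exists with probability $o(1)$.
With \eqref{eq:witness}, this gives the probability of a witness.
It also shows that we may work with this conditioning, with $(x_0,a)$ chosen uniformly.
Then $Q(x_0)$ is asymptotically uniform, since the number of $p_i\equiv4,7\bmod9$ tends to infinity.

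Put $b_i=\mu(\fl;\fp_i)$ in case II and $b=0$ in case III, and put $b_i'=\mu(\fp_i;0)x_{0,i}$.
For odd $x$ and even $c'\in\BF_3^\Sigma$, \eqref{eq:sym} gives
\[M(x,c')\equiv2\sum_in_ix_i\bigl((Rc')_i+c'_\infty b_i\bigr)\bmod\lambda.\]
Thus $x_0\in V_1$ means $\sum n_ix_{0,i}b_i=0$ in case II, and $a=0$ in case III. Each has probability $1/3$ given $x_0$.
With probability $1-o(1)$ we have $b'\notin\BF_3b$, and $b\ne0$ in case II.
The count in (1), applied to the rows other than $R_{i_0}$, then shows that $x_0$ and the even $c'$ with $Rc'+c'_\infty b\in\BF_3b'$ span a spread space.
This space contains $U_1$, which proves (a).
In (c), the form $x\mapsto\sum n_ix_ib_i'$ vanishes on $V_1^-$. So $Ry+y_\infty b=b'$ has a solution $y$, and it has the required properties.

For (b), let $V$ be the common kernel of the $R_i$ with $i\ne i_0$ not small.
Given its dimension $w\ge t-1$, it is a uniformly random subspace, and $V_1^+$ has codimension at most $r_0+1$ in it.
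The radical of $Q$ on even vectors has dimension $(\frac29+o(1))L$, while $s\sim L/2$.
So this radical meets $V$ trivially with probability $1-o(1)$.
The expected number of other $c\in V$ orthogonal to $V$ is at most $3^w\cdot3^{1-w}$.
Hence, with probability $1-o(1)$, the rank of $Q$ on $V_1^+$ is at least $t-2r_0-o(L)$.
\end{proof}

Call the outcome \emph{good} if the conclusions of (1), or (a)--(c) of (2), hold.
Let $D_m$ denote the following data: the forms $M_\fp\bmod\lambda^m$ for $\fp\in S$, the form $\xi_0\bmod\lambda^{m+2}$ and, in cases II and III only, $h_0$, $\xi_\fl$ and $\chi(W_\fl)$ modulo $\lambda^{m+2}$.
Then $D_m$ takes $\exp(O(L^2))$ values.
It determines $\CL\bmod\lambda^{m+1}$, $M\bmod\lambda^m$, and hence $\pair_j$ for $j<m$.
In case II it also determines $M_\infty\bmod\lambda^{m+1}$. Goodness depends only on $D_1$.
By \eqref{eq:expand}, each coordinate of $D_m$ is a sum of terms involving at most $m+1$ of the varying primes.

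We write tensors $\theta=\sum x_j\otimes x_j'$ as matrices $(\theta_{ab})$.
At level $m$ we only consider sums of products of eigenvectors with $\epsilon\epsilon'=(-1)^{m+1}$, and we put $\tilde\theta=\theta+(-1)^m\theta^T$.

\begin{lemma}\label{lem:cancel}
Let $m\ge1$, and fix a value of $D_m$ with good outcome.
Let $\CW$ be $V_1$ in case I. Otherwise let $\CW$ be $U_1$, or $U_1+\BF_3y$ when (c) applies.
Fix $c_j\in\CL$ and $c_j'\in\CO^\Sigma$ modulo $\lambda^{m+1}$, with reductions $x_j\in\CW$ and $x_j'$, and let $\theta=\sum x_j\otimes x_j'$ be a tensor of level $m$.
Assume that $\theta\in\CW\otimes\CW$ and $\tilde\theta\ne0$, or that we are in case I and the column $\infty$ of $\theta$ is non-zero.
Let $\psi$ be a character of $\CO/\lambda^{m+1}$ that is non-trivial on $\lambda^m\CO$.
Then the mean of $\psi(\sum M(c_j,c'_j))$, times the indicator of the value of $D_m$, is negligible.
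\end{lemma}

\begin{proof}
Take $d=m+2$. By Fourier expansion, the indicator is an average of functions of lower order, for any choice of $I$.
For a vector $x$, define linear forms $\xi_x$ and $h_x$ on polynomials: a monomial with first letter $Z_a$ and last letter $Z_b$ has $\xi_x=x_b$ and $h_x=x_ax_b$.
Lie polynomials of degree at least $2$ have coefficient sum zero, so $\xi_x$ kills brackets of two of them. On left-normed brackets,
\begin{equation}\label{eq:lie}
\begin{aligned}
\xi_x([Z_{a_1},\dots,Z_{a_j}])&=(-1)^{j-1}(x_{a_1}-x_{a_2})&&(j\ge2),\\
h_x([Z_{a_1},\dots,Z_{a_j}])&=2(x_{a_1}-x_{a_2})x_{a_j}&&(j\ge3\text{ odd}).
\end{aligned}
\end{equation}
By \eqref{eq:expand}, our function is $\omega^{\pm f}$ times a function of lower order, with $f$ as in Proposition~\ref{prop:milnor}.
On Lie polynomials, $\ell_a=\sum_jx'_{j,a}\xi_{x_j}$.
In case I, $\ell_0=\xi_x$ with $x\in V_1$ the column $\infty$ of $\theta$. Otherwise $\ell_0=0$.

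Suppose $x\ne0$. Choose $a$ above $C$ with $x_a\ne0$, and a multilinear bracket $Y_0=[Z_a,Z_l,\dots]$.
Then (i) holds with $Y=Y_0-\iota Y_0$.

Otherwise consider $\CT_0=\tr([Z_{a_1},\dots,Z_{a_{d-1}}]Z_l)$.
Its derivatives at $a_3,\dots,a_{d-2}$ are brackets of two Lie polynomials of degree at least $2$.
Also $\CT_0=(-1)^d\tr([Z_l,Z_{a_{d-1}},\dots,Z_{a_2}]Z_{a_1})$.
All our vectors vanish at $l$, so \eqref{eq:lie} gives
\[\pm\sum_a\ell_a(\partial_a\CT_0)=\begin{cases}\tilde\theta_{a_1a_2}&\text{if }d=3,\\ \tilde\theta_{a_1a_{d-1}}-\tilde\theta_{a_2a_{d-1}}&\text{if }d\ge4.\end{cases}\]
As $\CW$ is spread, this is non-zero for suitable $a_1,\dots,a_{d-1}$ above distinct indices of $C$.
Indeed, first choose $a_{d-1}$ so that its column is non-zero, and then use that this column is not constant above the other indices.
The condition on $\epsilon\epsilon'$ shows that $\CT=\CT_0-\iota\CT_0$ gives twice this value. So (ii) holds.
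\end{proof}

\begin{theorem}\label{thm:main2}
Fix $m\ge1$ and a typical box.
Condition on $D_1$, with good outcome, and on $\pair_j$ for $j<m$.
In cases II and III with $m\ge2$, assume that $V_2\cap U_2\subset\BF_3x_0$.
Then $\pair_m$ is uniformly distributed among the pairings satisfying \eqref{eq:parity} and, if $m=1$, \eqref{eq:Q}.
The error in the joint law of the condition and $\pair_m$ is negligible.
\end{theorem}

\begin{proof}
The characters of the space of pairings are given by the tensors $\theta\in V_m\otimes U_m$ of level $m$.
Lemma~\ref{lem:cancel} gives cancellation unless $\tilde\theta=0$, in which case $\theta\in(V_m\cap U_m)^{\otimes2}$.
For $m=1$ these are exactly the characters fixed by \eqref{eq:Q}.
For even $m$ there is no such $\theta\ne0$.
It remains to treat a non-zero symmetric $\theta$, with $m\ge3$ odd.

\emph{Case I.} Write $\theta=\sum\pm x_j\otimes x_j$ with $x_j\in V_m\cap U_m$.
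As $\pair_{m-1}=0$, it suffices to condition on $D_{m-1}$.
Choose lifts $c_j=c_j^*$ of $x_j$ with $Mc_j\equiv0\bmod\lambda^{m-1}$, depending only on $D_{m-1}$.
The vector $\lambda^{1-m}Mc_j\bmod\lambda$ is odd, hence orthogonal to $U_1$, hence in the image of $M\bmod\lambda$.
So changing $c_j$ by a multiple of $\lambda^{m-1}$ achieves $Mc_j\equiv0\bmod\lambda^m$.
The coefficients of $H=h_0$ are divisible by $\lambda^2$, so the change does not affect $H(c_j)\bmod\lambda^{m+1}$.
By Lemma~\ref{lem:diag}, the value of the pairing on $\theta$ is $-\nu\lambda^{-m}\sum\pm h_0(c_j)$.

Expand the indicator of $D_{m-1}$ into characters, and treat each one with $d=m$.
We obtain $\omega^f$ times a function of lower order, with some forms $\ell_a$ and with
\[\pm\ell_0=\sum\pm h_{x_j}+\xi_w.\]
Here $w\in\BF_3^{S'}$ depends on the character but not on $I$.
Let $Y_0=[Z_a,Z_l,\dots,Z_b]$. By \eqref{eq:lie}, $\pm\ell_0(Y_0-\iota Y_0)=\theta_{ab}+w_a+w_{\ov a}$.
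Choose $a$ above $C$ so that the row $a$ of $\theta$ is non-zero.
As $V_1$ is spread, this value is non-zero for some $b$ above another index of $C$.
Proposition~\ref{prop:milnor}(i) applies.

\emph{Cases II and III.} Here $\theta=\pm x_0\otimes x_0$, and (c) provides a vector $y$.
Fix $D_{m-1}$, and a lift $c_0=-c_0^*\in\CL/\lambda^m$ of $x_0$ with $Mc_0\equiv0\bmod\lambda^{m-1}$.
Let $w$ be the linear form $\lambda^{1-m}M(c_0,\cdot)\bmod\lambda$. It vanishes on odd vectors.
For $\theta'\in V_{m-1}\otimes U_{m-1}$ and $u\in U_1^+$, the tensor $\theta'+x_0\otimes(u\pm y)$ has non-zero symmetrization, because $y\notin U_1$.
By Lemma~\ref{lem:cancel} at level $m-1$, the value $w(y)$ is therefore uniform, conditionally on $D_{m-1}$, $\pair_{m-1}$ and $w|_{U_1}$.

Fix these three data, and one $n$ that realizes them. Let $w_0$ be its form $w$.
For this $n$, choose a lift $c_1=-c_1^*$ of $x_0$ with $Mc_1\equiv0\bmod\lambda^m$.
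Since $c_1\equiv c_0\bmod\lambda$, every $n$ with the same data has $M(c_1,\cdot)\equiv\lambda^{m-1}(w-w_0)\bmod\lambda^m$.
The form $w_0-w$ vanishes on $U_1$, so it equals $M(x,\cdot)\bmod\lambda$ for an odd $x$.
Then $c=c_1+\lambda^{m-1}x$ satisfies $Mc\equiv0\bmod\lambda^m$, and (c) gives
\[H(c)\equiv H(c_1)+2\lambda^m\bigl(w_0(y)-w(y)\bigr)\bmod\lambda^{m+1}.\]
The term $H(c_1)$ is determined by $D_{m-1}$. So $\langle x_0,x_0\rangle_m$ is uniform, by Lemma~\ref{lem:diag}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Theorem~\ref{thm:main2}, from $m=2$ on the spaces $V_m,U_m$ evolve, in the limit $X\to\infty$, by taking kernels of uniform pairings subject to \eqref{eq:parity}.
This process reaches $V_m=0$ almost surely, and then $U_m=U_\infty$.
We may therefore compute the law of $U_\infty$ from it, letting first $X$ and then $m$ tend to infinity.

\begin{proof}[Proof for type $\gamma$]
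Take a typical box in case I.
On $V_1\times V_1$, the pairing $\pair_1$ is a uniform alternating form in $t-1$ variables.
By the Selberg--Delange theorem, the parity of $t$ is equidistributed in $\CD$.
So the classical count of alternating matrices shows that the radical has dimension $j$ with limiting probability
\[\varpi_j=\frac\kappa2\prod_{i=1}^j\frac3{3^i-1},\qquad\sum_{j\ge0}\varpi_j=1.\]
A fixed vector of $U_1\setminus V_1$ is orthogonal to this radical with probability $3^{-j}$.
If it is not, then $U_2\subset\BF_3^{S'}$ and the type is not $\gamma$.
If it is, then $U_2$ has dimension $j+1$ and is not contained in $\BF_3^{S'}$.
By symmetry, $U_\infty$ is a uniform line in $U_2$, so it avoids $\BF_3^{S'}$ with probability $2\cdot3^j/(3^{j+1}-1)$.
By Lemma~\ref{lem:types}, the density of type $\gamma$ in $\CD$ is
\[\sum_{j\ge0}\frac{2\varpi_j}{3^{j+1}-1}=\frac23\sum_{j\ge0}\varpi_{j+1}=\frac23\Bigl(1-\frac\kappa2\Bigr).\qedhere\]
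\end{proof}

\begin{proof}[Proof for type $\alpha$]
The $n\le X$ that lie in $\CD$, lie in no box, or have no prime factor $\equiv2\bmod3$ number $O(X/(\log X)^{1/2})$.
Also $\sum_{n\le X}3^{2r_0-r}\ll X(\log X)^{-2/3+6\varepsilon}$.
So by \eqref{eq:witness}, the boxes that are not typical contribute $o(X/(\log X)^{1/3})$.

Take a typical box in case II or III, and condition on a witness and on a good value of $D_1$.
Put $N=\dim V_1^+$. Then $V_1^+\subset U_1^+$ and $\dim U_1^+=N+e$.
By Theorem~\ref{thm:main2}, a $j$-dimensional subspace of $V_1^+$ lies in $V_2$ with probability $3^{-j(N+e)+j(j+1)/2}$ if $Q$ vanishes on it, and with probability $0$ otherwise.
By (b), the form $Q$ vanishes on a proportion $3^{-j(j+1)/2}+o(1)$ of these subspaces.
So $V_2^+$ has the same limiting moments as the kernel of a uniform map $\BF_3^N\to\BF_3^{N+e}$.
It therefore has the same limiting law of dimensions \cite[Theorem 3.1]{Woo19}.
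A vector of $V_2^+\cap U_2^+$ lies in the radical of $Q$ on $V_1^+$, and each non-zero vector lies in $V_2$ with probability at most $3^{1-N}$.
By (b) again, $V_2^+\cap U_2^+=0$ with probability $1-o(1)$. So Theorem~\ref{thm:main2} applies at all later levels.
If $e=1$, the value $\langle x_0,x_0\rangle_1=-\nu Q(x_0)$ is asymptotically uniform.

It follows that the dimensions of $V_m^\pm,U_m^\pm$ for $m\ge2$ have the same limiting law as for $M=\lambda M'$, where $M'$ is the following Haar random matrix and $N\to\infty$.
It has $N+e$ even rows, one odd row, $N$ even columns and $e$ odd columns.
An entry lies in $\BZ_3$ if its row and column have the same parity, and in $\lambda\BZ_3$ otherwise.
The line $U_\infty$ is odd exactly when the odd row lies in the $\CO$-span of the even rows.

Divide the odd columns by $\lambda$. The even rows now form a Haar random square matrix over $\BZ_3$.
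The odd row becomes $\lambda(u,v/3)$, with $u\in\BZ_3^N$ and $v\in\BZ_3^e$ Haar random.
It lies in the $\CO$-span of the even rows if and only if $(u,v/3)$ lies in their $\BZ_3$-span.
This requires $3\mid v$, which has probability $3^{-e}$.
Given this, we have $j+1$ Haar random vectors in $\BZ_3^j$, with $j=N+e$, and their primitive relation is uniformly distributed.
Its last coefficient is a unit with probability $2\cdot3^j/(3^{j+1}-1)$, which tends to $2/3$.

By Lemma~\ref{lem:types} and Proposition~\ref{prop:first}, the proportion of type $\alpha$ in a typical box is therefore asymptotic to
\[\frac92\,3^{-t}\cdot\Bigl(\frac23+\frac13\cdot\frac13\Bigr)\cdot\frac23=\frac73\,3^{-t},\]
uniformly in the box. Summing over the boxes completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
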